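\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BBT}{\mathrm{BBT}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\Ft}{\mathcal{F}^{(\mathrm{t})}}
\newcommand{\baro}{\overline{\mathcal{O}}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[de]{Question}

\title{Asymptotic dimension of $\Out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

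\begin{abstract}
We show that $\Out(F_N)$ has finite asymptotic dimension, at most $20N^3$.
Finiteness also holds for $\Out(G)$ when $G$ is any hyperbolic group, a toral
relatively hyperbolic group, or a finitely generated right-angled Artin group.
This strengthens the boundary amenability theorem of Bestvina, Guirardel and
Horbez, and removes its torsion-freeness hypothesis for hyperbolic groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Asymptotic dimension is Gromov's large-scale analogue of covering dimension; see
\cite{BD} for a survey. Let $\Gamma$ be a countable group with a proper
left-invariant metric. An \emph{$r$-chain} is a finite sequence in which
consecutive points are at distance at most $r$. The \emph{$r$-components} of a
subset $A\subseteq\Gamma$ are the classes of points joined by $r$-chains in $A$.
We call $A$ \emph{$r$-bounded} if its $r$-components have uniformly bounded
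diameter.

\begin{de}[Asymptotic dimension]
Let $\chi_r(A)$ be the least number of $r$-bounded sets needed to cover $A$. Then
$\asdim A\le d$ means that $\chi_r(A)\le d+1$ for every $r>0$.
\end{de}

Finite asymptotic dimension is known for hyperbolic groups \cite{Roe}, for
relatively hyperbolic groups whose parabolic subgroups have it \cite{Osi}, for
arithmetic groups \cite{Ji} and for cubulated groups \cite{Wri}. For mapping class
groups it is a theorem of Bestvina, Bromberg and Fujiwara \cite{BBF}, and
Behrstock, Hagen and Sisto gave a bound quadratic in the complexity of the surface
\cite{BHS}. The case of $\Out(F_N)$ is recorded as an open problem in \cite{BHW}.
The closest result we know is the theorem of Bestvina, Guirardel and Horbez
\cite{BGH} that $\Out(F_N)$ is boundary amenable. This is a weaker property: it
follows from finite asymptotic dimension \cite{HR}, while the amenable group
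$\bbZ\wr\bbZ$ has infinite asymptotic dimension. We prove the following.

\begin{theo}[see Section~\ref{sec-main}]\label{main-0}
For every $N\ge 2$ we have $\asdim\Out(F_N)\le 20N^3$. More generally, $\Out(G)$
has finite asymptotic dimension whenever $G$ is
\begin{enumerate}
\item a hyperbolic group, possibly with torsion,
\item a torsion-free toral relatively hyperbolic group, or
\item a finitely generated right-angled Artin group.
\end{enumerate}
\end{theo}

In all these cases $\Inn(G)$ has finite asymptotic dimension, and therefore so
does $\Aut(G)$. We do not determine the exact value of $\asdim\Out(F_N)$; see
Section~\ref{sec-compl}.

\paragraph*{Applications.}
Theorem~\ref{main-0} implies \cite[Theorem~1.2]{BGH}. That paper treats hyperbolic
groups only when they are virtually torsion-free, and its authors expected the
restriction to be unnecessary. This is confirmed here.

\begin{cor}
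For every hyperbolic group $G$, the groups $\Out(G)$ and $\Aut(G)$ are boundary
amenable. Hence all their subgroups satisfy the Novikov conjecture.
\end{cor}

By \cite{KW}, the hyperbolic group that is not residually finite announced in
\cite{OAI} yields hyperbolic groups that are not virtually torsion-free.

Finite asymptotic dimension also has integral consequences. A torsion-free
subgroup $\Lambda$ of finite index in $\Out(F_N)$ has a finite classifying space
\cite{CuV}. So by \cite{Bar}, the assembly map
$H_*(B\Lambda;\mathbf K(R))\to K_*(R\Lambda)$ is split injective for every ring
$R$.

\paragraph*{Automorphisms of free products.}
As in \cite{BGH}, the proof is an induction over free products. Let
$$G=G_1*\dots*G_k*F_N,$$
where the $G_i$ are nontrivial countable groups, and let
$\calf=\{G_1,\dots,G_k\}$. The group $\Out(G,\Ft)$ consists of the outer
automorphisms that agree on each $G_i$ with a conjugation. The \emph{Kurosh rank}
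of $(G,\calf)$ is $\rho=k+N$.

\begin{theo}\label{main}
Let $D\ge1$, and assume that all the groups $G_i$ and $G_i/Z(G_i)$ have asymptotic
dimension at most $D$. Then
$$\asdim\Out(G,\Ft)\le 20\rho^2(\rho-1)+4\rho D.$$
\end{theo}

Apart from four sporadic cases, the finiteness hypothesis is necessary
(Proposition~\ref{necessary}).

\paragraph*{On the proof of Theorem~\ref{main}.}
Fix a simplicial tree $R$ in the Outer space of $(G,\calf)$. Twisting the action on
$R$ maps $\Gamma=\Out(G,\Ft)$ to the compactified Outer space $X$. We give each
automorphism a \emph{label}, in such a way that large balls of $\Gamma$ see few
labels, and automorphisms with the same label lie near a coset of the stabilizer of
a free factor. This cannot be done in one step. We do it near suitable compact
subsets of $X$.

For $G=F_N$, think of $R$ as a Cayley tree and of an automorphism as a tuple of
words of length about $\lambda$. Near a tree with dense orbits, we read a subword
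$J$ of length about $\eps\lambda$, starting at a carefully chosen branch point. Two
facts drive the argument.
\begin{itemize}
\item A limit tree has boundedly many orbits of directions at branch points. So a
ball of $\Gamma$ produces boundedly many words $J$, provided $\eps$ is small in
terms of the radius (Proposition~\ref{anchor}).
\item The word $J$ has a long self-overlap, realized by an element $h$ of a proper
free factor. Up to finite ambiguity, $h$ determines the automorphism modulo the
stabilizer of the conjugacy class of $h$ (Proposition~\ref{overlap}).
\end{itemize}
The label is the conjugacy class of $h$. The number $\eps$ depends on the compact
set, but the number of labels in a ball does not. A countable union theorem then
assembles these local constructions along a finite filtration of $X$ by
$\sigma$-compact sets.

Several ingredients come from earlier work. The induction, and its use for
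relatively hyperbolic and Artin groups, follow \cite{BGH}. Compact spaces are used
to build covers of bounded multiplicity in \cite{GWY,BB}. Stratifications and the
countable sum theorem are used in \cite{BHW} to bound the topological dimension of
boundaries. Section~\ref{sec-union} adapts the union and Hurewicz theorems of Bell
and Dranishnikov \cite{BD}; related union theorems appear in \cite{CJMST,Pil}. The
bound on directions is due to Gaboriau and Levitt \cite{GaL}, and to Horbez
\cite{Hor} for free products. We use neither subfactor projections nor the turning
classes of \cite{BGH}. The proof of Theorem~\ref{main} does not use \cite{BBF}, so
it also reproves finiteness for mapping class groups of punctured surfaces.

\paragraph*{Structure of the paper.}
Section~\ref{sec-back} collects the results we quote. Section~\ref{sec-union}
reduces the problem to finding labels, and Section~\ref{sec-labels} constructs
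them. Theorems~\ref{main} and~\ref{main-0} are proved in Section~\ref{sec-main}.
Section~\ref{sec-compl} discusses the hypotheses and the bound.

\section{Background}\label{sec-back}

\subsection{Asymptotic dimension}

We use the following facts freely \cite{BD,DS}. The asymptotic dimension of a
subset is unchanged by passing to a bounded neighborhood, and that of a finite
union is the maximum of the dimensions. For countable groups, it does not increase
when passing to a subgroup. It is unchanged by passing to a subgroup of finite
index, or to the quotient by a finite subgroup. An extension of $Q$ by $K$ has
dimension at most $\asdim K+\asdim Q$. Finally,
$\asdim(A*B)\le\max\{\asdim A,\asdim B,1\}$ \cite{BDK}.

The finite union theorem rests on the following standard observation.

\begin{lemma}\label{absorb}
Suppose that the $r$-components of $A$ have diameter at most $b$, and that the
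$(b+2r)$-components of $A'$ have diameter at most $b'$. Then the $r$-components of
$A\cup A'$ have diameter at most $b'+2(b+r)$.
\end{lemma}

\begin{proof}
Consider an $r$-chain in $A\cup A'$ that meets $A'$. Its successive points in $A'$
are at distance at most $b+2r$. Every other point of the chain is within $b+r$ of
one of them.
\end{proof}

\subsection{Free products and their trees}

An element or subgroup of $G$ is \emph{peripheral} if it is trivial or conjugate
into some $G_i$. All trees carry an isometric $G$-action in which each $G_i$ fixes
a point, and all maps between trees are equivariant. Simplicial actions have no
inversions of edges.

A \emph{free splitting} is a simplicial tree with trivial edge stabilizers and no
global fixed point. Its vertex stabilizers are the \emph{free factors}, and the
nonperipheral ones are called \emph{proper}. A \emph{Grushko tree} is a minimal
metric free splitting whose vertex stabilizers are peripheral. Its volume
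$\vol$ is the total length of the quotient graph. The pair $(G,\calf)$ is
\emph{sporadic} if $G$ is $G_1$, $\bbZ$, $G_1*G_2$ or $G_1*\bbZ$.

By Kurosh's theorem, a subgroup $H$ is a free product of peripheral subgroups and a
free group. This gives it a peripheral structure $\calf_{|H}$ and a Kurosh rank
$\rk H$. Free factors are malnormal and are closed under intersection. A
nonperipheral element is \emph{simple} if it is elliptic in some free splitting. It
then lies in a unique smallest free factor, which is proper.

Let $\baro$ be the unprojectivized closure of the space of Grushko trees, for the
topology given by the translation lengths $\|g\|_T$. A \emph{generalized branch
point} is a branch point, or a point with two directions that are exchanged by its
stabilizer. A \emph{natural edge} is a maximal nondegenerate segment with no
generalized branch point in its interior. The constant $\BBT(f)$ of a map $f$ is
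the supremum of $d(f(y),[f(x),f(z)])$ over all $y\in[x,z]$. For nonsporadic
$(G,\calf)$ we quote the following; see also \cite[Section~2]{BGH}.

\begin{enumerate}
\item[(T1)] \cite[Theorems~1 and~2]{Hor} The space $\baro$ consists of the minimal
nontrivial \emph{very small} trees. This means that tripod stabilizers are trivial,
and that nontrivial arc stabilizers are cyclic, root-closed and nonperipheral.
These trees are irreducible. The projectivization of $\baro$ is compact and
metrizable, of dimension $3N+2k-4$. In particular, a simplicial tree in $\baro$ has
at most $3\rho-3$ orbits of natural edges.

\item[(T2)] \cite{Lev1}, \cite[Section~4]{Hor} A tree in $\baro$ with dense orbits
has trivial arc stabilizers. Any other tree in $\baro$ collapses onto a very small
simplicial tree whose edges are its natural edges (the \emph{Levitt
decomposition}).

\item[(T3)] \cite[Theorem~5.3 and its proof]{Hor} If $T\in\baro$ has dense orbits,
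there are Grushko trees $U$ of arbitrarily small volume with $1$-Lipschitz maps
$U\to T$.

\item[(T4)] \cite[Lemma~3.1]{BFH}, \cite[Proposition~3.12]{Hor2} If $U$ is a
Grushko tree and $T\in\baro$, every Lipschitz map $f:U\to T$ satisfies
$\BBT(f)\le\mathrm{Lip}(f)\vol(U)$.

\item[(T5)] \cite{GaL}, \cite[Section~4]{Hor} Let $T$ be a minimal nontrivial tree
with trivial arc stabilizers, and let $\nu(y)$ be the number of $G_y$-orbits of
directions at $y$. Then
$$\sum_{y\in T/G}\bigl(2\rk G_y+\nu(y)-2\bigr)\le 2\rho-2 .$$
All terms are nonnegative. In particular $\rk G_y<\rho$ for every $y$. This holds
whenever $\rho\ge2$, sporadic cases included.
\end{enumerate}

The topology of $\baro$ is also the equivariant Gromov--Hausdorff topology
\cite[Section~1]{Hor}. So if $T_n\to T$, we can choose for every $y\in T$ points
$y_n\in T_n$ such that $d(y_n,gz_n)\to d(y,gz)$ for all $y,z\in T$ and $g\in G$. We
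fix such a choice, and write $p_n\to y$ if $d(p_n,y_n)\to0$. Segments converge if
their endpoints do, and then so do the lengths of their intersections. If $g$ is
hyperbolic in $T$, points on its axis are limits of points on its axes in the
$T_n$. A nontrivial peripheral element has a unique fixed point in each tree, and
these fixed points converge.

\begin{lemma}\label{lift}
Let $f:U\to T$ be a map between trees, and let $[a,b]$ and $[a',b']$ be segments of
$U$. If $[f(a),f(b)]\cap[f(a'),f(b')]$ has length greater than $2\BBT(f)$, then
$[a,b]\cap[a',b']$ is nondegenerate.
\end{lemma}

\begin{proof}
Name the endpoints so that $f(a)$ and $f(a')$ lie on the same side of the
intersection. Then $[f(a),f(a')]$ and $[f(b),f(b')]$ are more than $2\BBT(f)$
apart. If $[a,b]\cap[a',b']$ had at most one point, some point would lie on both
$[a,a']$ and $[b,b']$. Its image would be within $\BBT(f)$ of both segments.
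\end{proof}

\section{Union theorems and reduction to labelling}\label{sec-union}

In this section $\Gamma$ is any countable group, $X$ is a compact metrizable space,
and $x:\Gamma\to X$ is any map. For $V\subseteq X$ we write
$\Gamma[V]=x^{-1}(V)$.

\begin{de}[Colorable sets]
A subset of $X$ is \emph{$m$-colorable} if it is a countable union of compact sets
$K$ with the following property: for every $r$, there is an open set
$V\supseteq K$ with $\chi_r(\Gamma[V])\le m$.
\end{de}

\begin{lemma}\label{countable}
Let $Z$ be $m$-colorable and let $r>0$. There are open sets
$V_1\subseteq V_2\subseteq\cdots$ covering $Z$ such that
$\chi_r(\Gamma[V_i])\le m$ for all $i$. In particular, if $X$ is $m$-colorable,
then $\asdim\Gamma\le m-1$.
\end{lemma}

\begin{proof}
Write $Z=\bigcup_{i\ge1}K_i$ as in the definition, and set $V_0=\emptyset$. Suppose
that $\Gamma[V_i]$ is covered by $m$ sets whose $r$-components have diameter at
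most $b$. Choose an open set $V\supseteq K_{i+1}$ with
$\chi_{b+2r}(\Gamma[V])\le m$, and set $V_{i+1}=V_i\cup V$. Uniting the two covers
color by color, Lemma~\ref{absorb} gives $\chi_r(\Gamma[V_{i+1}])\le m$. If $Z=X$,
then $V_i=X$ for some $i$, by compactness.
\end{proof}

\begin{de}[Labelled sets]
A compact set $Y\subseteq X$ is \emph{$(p,d)$-labelled} if for every $s>0$ there are
an open set $V\supseteq Y$ and a map $c$ from $\Gamma[V]$ to some set, such that
\begin{enumerate}
\item $c$ takes at most $p$ values on each ball of radius $s$ in $\Gamma$, and
\item the set $Q=\{\gamma^{-1}\gamma'\mid c(\gamma)=c(\gamma')\}$ has asymptotic
dimension at most $d$.
\end{enumerate}
\end{de}

\begin{prop}\label{step}
Let $Z\subseteq X$ be $m$-colorable, with $m\ge d+1$. Let $\mathcal K$ be a
countable family of compact subsets of $X$. Assume that for each $K\in\mathcal K$,
every compact subset of $K\setminus Z$ is $(p,d)$-labelled. Then
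$Z\cup\bigcup_{K\in\mathcal K}K$ is $(m+p)$-colorable.
\end{prop}

We first show how to add a single color.

\begin{lemma}\label{one-color}
Let $A,W,Q\subseteq\Gamma$ satisfy $\chi_r(A)\le m$ and $\asdim Q\le m-1$. Assume
that for some $s\ge4mr$, every $s$-component of $W$ lies in a left translate of
$Q$. Then $\chi_r(A\cup W)\le m+1$.
\end{lemma}

\begin{proof}
Cover $A$ by sets $A^1,\dots,A^m$ whose $r$-components have diameter at most $b$.
By translating one cover of $Q$, write $W=W^1\cup\dots\cup W^m$ so that the
$(b+2r)$-components of $W^j\cap C$ are bounded, uniformly over all $j$ and all
$s$-components $C$ of $W$. For $1\le j\le m$, let
$$S_j=\{\gamma\mid (2j-1)r<d(\gamma,W)\le 2jr\}.$$
These shells are more than $r$ apart, so $\bigcup_j(A^j\cap S_j)$ is $r$-bounded.
This is the new color.

It remains to check that $(A^j\setminus S_j)\cup W^j$ is $r$-bounded. An $r$-chain
in this set cannot cross $S_j$. If it stays at distance more than $2jr$ from $W$,
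it lies in $A^j$. Otherwise it stays within $(2m-1)r$ of $W$. Nearest points in $W$
then form an $s$-chain, so the original chain lies in $A^j\cup(W^j\cap C)$ for a
single $C$. Lemma~\ref{absorb} bounds its diameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Fix $K\in\mathcal K$ and $r>0$, and set $s=4(m+p)r$. Let $(V_i)$ be given by
Lemma~\ref{countable} for $Z$ and $r$. The set $Y=K\setminus\bigcup_iV_i$ is a
compact subset of $K\setminus Z$. Choose $V$, $c$ and $Q$ for $Y$ and the radius
$ps$. By compactness, $K\subseteq V\cup V_{i_0}$ for some $i_0$.

For $\gamma\in\Gamma[V]$ and $0\le i\le p$, let $L_i(\gamma)$ be the set of values
of $c$ on the closed ball of radius $is$ about $\gamma$. These sets increase with
$i$, are nonempty, and have at most $p$ elements. So $\Gamma[V]$ is covered by the
$p$ sets
$$W_i=\{\gamma\in\Gamma[V]\mid L_i(\gamma)=L_{i+1}(\gamma)\},\qquad 0\le i<p.$$
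If $\gamma,\gamma'\in W_i$ are at distance at most $s$, then
$L_i(\gamma')\subseteq L_{i+1}(\gamma)=L_i(\gamma)$, and symmetrically. Thus $L_i$
is constant on each $s$-component of $W_i$. Such a component is therefore within
$ps$ of a single fiber of $c$, so it lies in a left translate of the
$ps$-neighborhood of $Q$.

Starting from $A=\Gamma[V_{i_0}]$, add $W_0,\dots,W_{p-1}$ one at a time using
Lemma~\ref{one-color}. This gives $\chi_r(\Gamma[V\cup V_{i_0}])\le m+p$.
\end{proof}

\section{Labelling automorphisms}\label{sec-labels}

Throughout this section, $(G,\calf)$ is nonsporadic and $\Gamma=\Out(G,\Ft)$. We
assume given a number $d$ such that
\begin{equation}\label{hyp}
\asdim\mathrm{Stab}_\Gamma([A])\le d\quad\text{for every proper free factor }A,
\end{equation}
where $[A]$ denotes the conjugacy class. The stabilizer of the conjugacy class of a
simple element preserves the class of its smallest free factor, so it also has
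dimension at most $d$.

By (T1), there is a finite sum $\lambda(T)=\sum_g\|g\|_T$ that is positive on all of
$\baro$, and $X=\{T\in\baro\mid\lambda(T)=1\}$ is compact. For an automorphism
$\phi$, let $T^\phi$ be the tree $T$ with $g$ acting as $\phi(g)$. Then
$(T^\phi)^\psi=T^{\phi\psi}$, and $T^\phi\in\baro$ depends only on the outer class
$\Phi$. Fix a Grushko tree $R$ with edges of length $1$, and set
$$\lambda(\Phi)=\lambda(R^\Phi),\qquad x(\Phi)=R^\Phi/\lambda(\Phi)\in X.$$
If $x(\Phi_n)\to T$, then $x(\Phi_n\Psi)\to T^\Psi/\lambda(T^\Psi)$ for every
$\Psi\in\Gamma$.

\subsection{Trees without dense orbits}

\begin{prop}\label{simplicial}
The trees of $X$ without dense orbits are covered by countably many compact sets,
each of which is $(3\rho-3,d)$-labelled.
\end{prop}

\begin{proof}
Let $S\in\baro$ be simplicial, with one orbit of edges, of length $1$. There are
countably many such trees, since their vertex groups are generated by finitely many
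elements and finitely many conjugates of the $G_i$. For $t\in\mathbb N$, let
$K(S,t)$ be the set of $T\in X$ that admit a $t$-Lipschitz alignment-preserving map
to $S$. By (T2), these sets cover the trees without dense orbits.

\smallskip\noindent\textbf{Claim 1:} $K(S,t)$ is closed.

Let $T_n\to T$, with such maps $\pi_n:T_n\to S$. For $y\in T$, each element of $G$
moves the points $\pi_n(y_n)$ by a bounded amount. As $S$ is irreducible, these
points stay in a bounded set. So the $\pi_n$ induce a $t$-Lipschitz
alignment-preserving map $\pi$ from $T$ to an ultrapower of $S$. The invariant
subtree $\pi(T)$ contains the minimal subtree $S$. Hence $\pi^{-1}(S)$ is a nonempty
invariant subtree of $T$, and it equals $T$.

\smallskip\noindent\textbf{Claim 2:} A tree $T\in\baro$ has alignment-preserving
maps to at most $3\rho-3$ such trees $S$.

Let $\pi:T\to S$ be such a map, and suppose that $\pi(y)$ is interior to an edge.
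Every component of $T\setminus\{y\}$ contains a translate of every segment of $T$,
so $\pi$ is constant on none of them. Since $\pi$ preserves alignment, there are
exactly two components, and they are sent to opposite sides of $\pi(y)$. No element
exchanges them, because $S$ has no inversions. So the preimage of an open edge of
$S$ lies in a natural edge of $T$. It follows that $S$ is obtained from the Levitt
decomposition of $T$ by collapsing all orbits of edges but one. Now apply (T1).

\smallskip\noindent\textbf{Claim 3:} $\asdim\mathrm{Stab}_\Gamma(S)\le d$.

If $S$ is a free splitting, some vertex group is a proper free factor, because
$(G,\calf)$ is nonsporadic. A subgroup of index at most $2$ of the stabilizer
preserves its conjugacy class.

Otherwise it suffices to show that a generator of the edge group is simple. Map a
subdivided Grushko tree simplicially to $S$, collapsing the edges sent to points.
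Then fold pairs of adjacent edges with the same image that lie in distinct orbits,
for as long as possible. We end with a free splitting that maps onto $S$, not
injectively. It therefore has two distinct edges $e$ and $ge$ with the same origin
and the same image. The element $g\neq1$ is elliptic in this free splitting and
fixes an edge of $S$. Since free factors are malnormal, the whole edge group is
elliptic.

\smallskip
We label $\Phi$ by the coset $\Phi\,\mathrm{Stab}_\Gamma(S)$. Claim~3 gives the
second condition in the definition. Suppose that the first fails, for some radius
$s$, on every neighborhood of $K(S,t)$. After extraction we find $\Phi_n$ with
$x(\Phi_n)\to T$, and elements $\Psi_1,\dots,\Psi_{3\rho-2}$ in distinct cosets,
such that each $x(\Phi_n\Psi_i)$ converges to a point of $K(S,t)$. Then $T$ has
alignment-preserving maps to the $3\rho-2$ distinct trees $S^{\Psi_i^{-1}}$,
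contradicting Claim~2.
\end{proof}

\subsection{The overlap lemma}

In this subsection and the next, $T\in X$ has dense orbits, and
$T_n=R^{\phi_n}/\lambda(\Phi_n)$ converges to $T$. All edges of $T_n$ have the same
length.

Let $U$ be a Grushko tree, and let $f:U\to T$ be linear on edges. By approximating
the images of representatives of the vertex orbits, we obtain maps $f_n:U\to T_n$,
linear on edges, with $f_n(u)\to f(u)$ for every $u\in U$. If $f$ is $1$-Lipschitz,
then $f_n$ is $2$-Lipschitz for large $n$. All these maps are onto, by minimality.
So (T3) and (T4) show that $\vol(T_n)\to0$, and that
\begin{equation}\label{small}
\begin{gathered}
\text{for every $\beta>0$, we can choose $U$, $f$ and $f_n$ so that}\\
\text{$\BBT(f)\le\beta$, and $\BBT(f_n)\le\beta$ for all large $n$.}
\end{gathered}
\end{equation}
The \emph{overlap} of $h\in G$ on a segment $I$ is the length $|I\cap hI|$.

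\begin{prop}[Overlap lemma]\label{overlap}
Let $I_n\subseteq T_n$ be segments converging to a nondegenerate segment
$I\subseteq T$.
\begin{enumerate}
\item For every $\delta>0$ there is a finite subset of $G$ which, for all large
$n$, contains every element whose overlap on $I_n$ is at least $\delta$.
\item There is $\delta>0$ such that, for all large $n$, some simple element has
overlap at least $\delta$ on $I_n$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first assertion, apply \eqref{small} with $\beta<\delta/4$. Choose
$a,b\in U$ with $I=[f(a),f(b)]$. For large $n$, an element $h$ with overlap at least
$\delta$ on $I_n$ has overlap at least $\delta/2$ on $[f_n(a),f_n(b)]$. By
Lemma~\ref{lift}, it has positive overlap on $[a,b]$. Only finitely many elements
do, because edge stabilizers in $U$ are trivial.

We prove the second assertion in three steps.

\smallskip\noindent\textbf{Step 1:} On every nondegenerate segment $J\subseteq T$,
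some hyperbolic element has positive overlap.

Take a $1$-Lipschitz map $f:U\to T$, linear on edges, with $2\vol(U)<|J|$. Fix
representatives of the orbits of oriented edges of $U$. Their images have total
length less than $|J|$. The image of some finite edge path contains $J$. So we can
orient $J$ and subdivide it into segments $J_i$, each having a translate $g_iJ_i$
that lies in the image of a representative, with matching orientation. Comparing
lengths, two translates $g_iJ_i$ and $g_{i'}J_{i'}$ with $i\ne i'$ share a
nondegenerate segment, with the same orientation. Then $g_{i'}^{-1}g_i$ moves a
subsegment of $J_i$ into $J_{i'}$ and respects the orientation of $J$. It is
therefore hyperbolic.

\smallskip\noindent\textbf{Step 2:} Lifting the segment to a tree of prescribed
volume.

If $\calf\ne\emptyset$, let $U_0$ be a Grushko tree in which every vertex has
nontrivial stabilizer. If $\calf=\emptyset$, choose a basis of $G$ containing an
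element $a$ that is hyperbolic in $T$. (If all elements of a basis are elliptic, two
of them have distinct fixed points, and their product is primitive and hyperbolic.)
Then let $U_0$ be the Cayley tree of this basis.

Construct $f:U_0\to T$ and $f_n:U_0\to T_n$ as above, with $f_n$ sending vertices to
vertices. In the second case, send the base vertex to the axis of $a$. In both cases
$f_n$ collapses no edge, and at every vertex two edges are sent to distinct
directions.

Some edge $e_0$ of $U_0$ has $f(e_0)\cap I$ nondegenerate. Shrinking $I$ and $I_n$,
we may assume that $I_n\subseteq f_n(e_0)$. Cut $I$ into eight equal pieces. By
Step~1, there are $\delta_0>0$ and nonperipheral elements $h_1,\dots,h_8$ such that,
for large $n$, the overlap of $h_i$ on the $i$-th of eight equal pieces of $I_n$ is
at least $\delta_0$. Fix $v>0$ with $v<\delta_0/2$ and $v<|I|/20$.

Subdivide and metrize $U_0$ so that $f_n$ is simplicial and isometric on edges. Its
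volume is then at least $|I_n|$. Factor $f_n$ as a sequence of Stallings folds. Each
fold identifies two edges in distinct orbits, since $T_n$ has trivial edge
stabilizers. So each fold lowers the volume by the length of one edge of $T_n$. The
intermediate trees have no vertex of valence one, so they are Grushko trees. Since
$\vol(T_n)\to0$, for large $n$ one of them, say $U$, satisfies
$$v/2\le\vol(U)\le v.$$
The map $U\to T_n$ has $\BBT$ at most $v$. It sends a segment $\tilde I$, contained
in the image of $e_0$, isometrically onto $I_n$.

\smallskip\noindent\textbf{Step 3:} Finding the simple element.

Let $e$ be a longest natural edge of $U$, so that $v/(6\rho)\le|e|\le v$. Let $S$ be
the free splitting obtained by collapsing all natural edges outside the orbit of
$e$. Orient the translates of $e$ equivariantly.

Assume first that $\tilde I$ contains at most two translates of $e$. It then meets
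the interiors of at most four. So some subsegment $\sigma\subseteq\tilde I$ of length
at least $(|I_n|-4v)/3\ge|I_n|/4$ is collapsed to a vertex of $S$. Its image in $T_n$
contains one of the eight pieces, say the $i$-th. As $\delta_0>2v$,
Lemma~\ref{lift} shows that $h_i\sigma$ meets $\sigma$. Thus $h_i$ fixes a vertex of
$S$. It is simple, and its overlap on $I_n$ is at least $\delta_0$.

Assume now that $\tilde I$ contains three translates $e_1,e_2,e_3$ of $e$, which we
take to be consecutive. Let $ge_1=e_2$ and $g'e_2=e_3$. Each of $g$, $g'$ and $g'g$
has overlap at least $|e|$ on $\tilde I$, hence on $I_n$. We show that one of them is
simple.

If $e_1$ and $e_2$ point the same way along $\tilde I$, then $g$ has translation
length one edge in $S$. It is then a stable letter for $S$, and $\langle g\rangle$
is a proper free factor. The same applies to $g'$. Otherwise $g$ and $g'$ fix the
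two endpoints of the image of $e_2$ in $S$, and we are done unless both are
peripheral.

In that last case they fix vertices $w$ and $w'$ of $U$, and $[w,w']$ contains
exactly one translate of $e$, namely $e_2$. Delete the orbit of $e_2$, and add the
orbit of a new edge joining $w$ to $w'$. The result is again a free splitting with
peripheral vertex groups. Collapse the new orbit. The tree obtained has no global
fixed point, since otherwise $G$ would have a one-edge free splitting with
peripheral vertex groups, and would be sporadic. The element $g'g$ is elliptic in
this tree. It is hyperbolic in $U$, hence nonperipheral. So it is simple.

The second assertion follows, with $\delta=\min\{\delta_0,v/(6\rho)\}$.
\end{proof}

\subsection{Anchors}

We need segments of $T_n$ that coincide exactly, and not only in the limit. For a
nontrivial subgroup $H$ and a tree $S$, let $S_H$ be the minimal $H$-invariant
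subtree, or the fixed point of $H$. For $b\in G$, the \emph{bridge} of $(H,b)$ in $S$
is the shortest segment from $S_H$ to $bS_H$, oriented away from $S_H$.

\begin{de}[Anchor]
Let $T$ have dense orbits. For $j\ge1$, the pair $(H,b)$ is an \emph{anchor of type
$j$} for $T$ if $H$ is the stabilizer of a point of $T$, has Kurosh rank $j$, and
does not contain $b$. It is an \emph{anchor of type $0$} if the action on $T$ is
free, $H$ is infinite cyclic, and $T_H\cap bT_H=\emptyset$.
\end{de}

Set $M_0=4\rho(\rho-1)$, and $M_j=2\rho-2j$ for $1\le j<\rho$.

\begin{prop}\label{anchor}
The bridge of an anchor in $T$ is nondegenerate, and it is the limit of its bridges
in the trees $T_n$. Given finitely many anchors of type $j$, there is $\eps>0$ such
that, for all large $n$, the initial segments of length $\eps$ of their bridges in
$T_n$ lie in at most $M_j$ orbits of oriented segments.
\end{prop}

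\begin{proof}
Suppose first that $j\ge1$. Let $H$ be the stabilizer of $y\in T$, and write
$H_n=(T_n)_H$.

\smallskip\noindent\textbf{Claim:} For every $z\in T$, the projections of $z_n$ to
$H_n$ converge to $y$.

This is clear if $H$ is peripheral. Otherwise fix $\beta>0$ and apply \eqref{small}.
Choose $u\in U$ with $f(u)=z$, and let $q$ be its projection to $U_H$. The point $q$
lies on the axis of some $h\in H$, so $q\in[h^{-1}q,hq]$. We draw two conclusions.

First, arc stabilizers of $T$ are trivial, so $[y,f(q)]$ meets its translates under
$h^{\pm1}$ only at $y$. The distance from $f(q)$ to $[h^{-1}f(q),hf(q)]$ is therefore
at least $d(f(q),y)$. Hence $d(f(q),y)\le\beta$.

Second, $h$ is hyperbolic in $T_n$. The distance from $f_n(q)$ to its axis equals
the distance from $f_n(q)$ to $[h^{-1}f_n(q),hf_n(q)]$. Hence
$d(f_n(q),H_n)\le\beta$.

Let $p_n$ be the projection of $f_n(u)$ to $H_n$. Since $H_n\subseteq f_n(U_H)$, we
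can write $p_n=f_n(u')$ with $u'\in U_H$, and then $q\in[u,u']$. So $f_n(q)$ is within
$\beta$ of a point of $[f_n(u),p_n]$. That point is within $2\beta$ of $H_n$, hence
of $p_n$. Thus $d(f_n(q),p_n)\le3\beta$, and $\limsup d(p_n,y_n)\le4\beta$. As
$d(f_n(u),z_n)\to0$ and $\beta$ is arbitrary, the claim follows.

\smallskip
By the claim we may take $y_n\in H_n$. Applying it to $by$ and $b^{-1}y$ shows that
the intersections of $[y_n,by_n]$ with $H_n$ and with $bH_n$ have length tending to
$0$. What remains of $[y_n,by_n]$ is the bridge, which therefore converges to
$[y,by]$.

Now take two anchors whose bridges in $T$ have initial directions in the same orbit.
Conjugating one of them, we may assume that these directions are equal. The anchors
are then of the form $(H,b)$ and $(H,b')$, with the same $H$. The segments
$[y_n,by_n]$ and $[y_n,b'y_n]$ share an initial segment of length bounded below, and
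they leave $H_n$ after a length tending to $0$. So they leave it at the same point,
and the two bridges share an initial segment of length bounded below. By (T5), there
are at most $2\rho-2j$ orbits of directions at points whose stabilizer has rank $j$.
This settles the case $j\ge1$.

Suppose now that $j=0$. The bridge joins two disjoint axes. Approximate on each axis
a segment that contains the endpoint of the bridge in its interior. This shows that
the bridges converge.

After conjugation, we may assume that bridges starting in the same orbit of $T$ start
at the same point $y$. Let $\nu$ be the valence of $y$, and choose points
$y^1,\dots,y^\nu$, one in each direction at $y$. If $z$ lies in the same direction as
$y^i$, then $[z_n,y^i_n]$ stays at a definite distance from $y_n$. So consider an
anchor whose axis uses the directions $i,i'$ at $y$, and whose bridge leaves in the
direction $i''$. For large $n$, its bridge in $T_n$ starts exactly at the center of
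the tripod $y^i_n,y^{i'}_n,y^{i''}_n$. From there it follows the segment to
$y^{i''}_n$ for a length bounded below.

The convex hull of the points $y^i_n$ has at most $\nu-2$ branch points. So there are
at most $\nu(\nu-2)$ possible initial segments. By (T5), the sum of these numbers
over all orbits of points is at most $2\rho(2\rho-2)=M_0$.
\end{proof}

\subsection{Trees with dense orbits}

\begin{prop}\label{dense}
Let $Y\subseteq X$ be a compact set of trees with dense orbits. Assume that one pair
$(H,b)$ is an anchor of type $j$ for every tree in $Y$. Then $Y$ is
$(2M_j,d)$-labelled.
\end{prop}

\begin{proof}
Fix $s>0$, and let $B\subseteq\Gamma$ be the ball of radius $s$ about the identity.
Given $\Phi\in\Gamma$ with representative $\phi$, let $J_\ell(\Phi)$ be the $G$-orbit
of the initial segment of length $\ell$ of the bridge of $(\phi(H),\phi(b))$ in $R$.
This is defined when the bridge is long enough, and it does not depend on $\phi$.
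Note that this bridge is also the bridge of $(H,b)$ in $R^\phi$.

\smallskip\noindent\textbf{Claim 1:} There are $\eps>0$ and an open set
$V'\supseteq Y$ such that, for all $\Phi\in\Gamma$ and all
$\ell\le\eps\lambda(\Phi)$, the map $J_\ell$ is defined on $\Phi B\cap\Gamma[V']$ and
takes at most $M_j$ values there.

Otherwise, let $\Phi_n$ be a counterexample for $\eps=1/n$ and for the
$1/n$-neighborhood $V'_n$ of $Y$. After extraction, $x(\Phi_n)$ converges to a tree
$T$, and the nonempty set $B'=\{\Psi\in B\mid x(\Phi_n\Psi)\in V'_n\}$ does not depend
on $n$. For $\Psi\in B'$, the tree $T^\Psi$ is a multiple of a tree in $Y$. So $T$ has
dense orbits, and $(\psi(H),\psi(b))$ is an anchor of type $j$ for $T$. Its bridge in
$R^{\phi_n}$ is the one that defines $J_\ell(\Phi_n\Psi)$. This contradicts
Proposition~\ref{anchor}.

\smallskip
Choose $L>2\max|\log\lambda(T^\Psi)|$, the maximum being taken over $T\in X$ and
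$\Psi\in B$. Then $\log\lambda$ varies by less than $L$ on every ball $\Phi B$. Set
$$\ell(\Phi)=\eps\exp\bigl(L\lfloor L^{-1}\log\lambda(\Phi)\rfloor-L\bigr),
\qquad J(\Phi)=J_{\ell(\Phi)}(\Phi).$$
We have $\eps e^{-2L}\le\ell(\Phi)/\lambda(\Phi)\le\eps e^{-L}$. On $\Phi B$, the
function $\ell$ takes at most two values, and both are at most $\eps\lambda(\Phi)$.
By Claim~1, $J$ takes at most $2M_j$ values on $\Phi B\cap\Gamma[V']$.

For each orbit of oriented segments of $R$, choose a representative, and a simple
element whose overlap on it is maximal among simple elements. The maximum exists,
because only finitely many elements have positive overlap. Let $c(\Phi)$ be the
conjugacy class of the element chosen for $J(\Phi)$. Then $c$ takes at most $2M_j$
values on each ball of radius $s$.

\smallskip\noindent\textbf{Claim 2:} There are an open set $V$ with
$Y\subseteq V\subseteq V'$ and a finite set $\Omega$ of simple conjugacy classes such
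that $\Phi^{-1}(c(\Phi))\in\Omega$ for all $\Phi\in\Gamma[V]$.

Otherwise we find $\Phi_n$ such that $T_n=x(\Phi_n)$ converges to some $T\in Y$ and
the classes $\Phi_n^{-1}(c(\Phi_n))$ are pairwise distinct. Let $I_n$ be the initial
segment of length $\ell(\Phi_n)/\lambda(\Phi_n)$ of the bridge of $(H,b)$ in $T_n$.
By Proposition~\ref{anchor}, a subsequence of $(I_n)$ converges to a nondegenerate
segment. The class $\Phi_n^{-1}(c(\Phi_n))$ contains an element $h_n$ whose overlap
on $I_n$ is maximal among simple elements. By the second assertion of
Proposition~\ref{overlap}, these overlaps are bounded below. By the first, the $h_n$
take finitely many values, a contradiction.

\smallskip
If $\Phi,\Phi'\in\Gamma[V]$ have the same label, then $\Phi^{-1}\Phi'$ sends some
class in $\Omega$ to a class in $\Omega$. The elements of $\Gamma$ with this property
form a finite union of cosets of stabilizers of simple conjugacy classes. This set
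has asymptotic dimension at most $d$.
\end{proof}

\section{Proof of the main theorem and applications}\label{sec-main}

\subsection{Proof of the main theorem}

We first carry out the inductive step.

\begin{theo}\label{inductive}
If $(G,\calf)$ is nonsporadic and \eqref{hyp} holds, then
$\asdim\Out(G,\Ft)\le d+10\rho^2$.
\end{theo}

\begin{proof}
Let $\mathcal V$ be the set of nontrivial point stabilizers of the trees in $\baro$
that have trivial arc stabilizers. By (T5), their Kurosh ranks lie between $1$ and
$\rho-1$. A group in $\mathcal V$ contains every conjugate of a $G_i$ that it meets
nontrivially. So it is generated by finitely many such conjugates and finitely many
elements, and $\mathcal V$ is countable.

If $H\subsetneq H'$ both lie in $\mathcal V$, then $\rk H<\rk H'$. Indeed, let $H$ be
the stabilizer of a point $y$ in a tree $T$ with trivial arc stabilizers. As $y$ is
the only point fixed by $H$, the group $H'$ is not elliptic in $T$, and
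$y\in T_{H'}$. In particular $H'$ is neither peripheral nor cyclic. Now apply (T5)
to the action of $(H',\calf_{|H'})$ on $T_{H'}$.

Let $Z_\rho\subseteq X$ be the union of the compact sets given by
Proposition~\ref{simplicial}. By Proposition~\ref{step} with $Z=\emptyset$, it is
$(d+1+3\rho-3)$-colorable. For $H\in\mathcal V$, let $K_H$ be the compact set of trees
in $X$ in which every element of $H$ is elliptic. For $j=\rho-1,\dots,1$, set
$$Z_j=Z_{j+1}\cup\bigcup_{H\in\mathcal V,\ \rk H=j}K_H .$$
Let $H\in\mathcal V$ have rank $j$, and let $T\in K_H\setminus Z_{j+1}$. Then $T$ has
dense orbits, hence trivial arc stabilizers, so $H$ fixes a point of $T$. The
stabilizer of this point has rank at most $j$, because $T\notin Z_{j+1}$. It is
therefore equal to $H$. Thus, for any fixed $b\notin H$, the pair $(H,b)$ is an anchor
of type $j$ for every tree in $K_H\setminus Z_{j+1}$. By Propositions~\ref{dense}
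and~\ref{step}, passing from $Z_{j+1}$ to $Z_j$ costs at most $2M_j$ colors.

If $\calf\neq\emptyset$, then $Z_1=X$, because $G_1\in\mathcal V$. If
$\calf=\emptyset$, the trees outside $Z_1$ are free and have dense orbits. They are
covered by the countably many compact sets
$$\{T\in X\mid \|a\|_T\ge 1/t\ \text{ and }\
d(T_{\langle a\rangle},bT_{\langle a\rangle})\ge1/t\},
\qquad a,b\in G,\ t\ge1\text{ an integer}.$$
On such a set, $(\langle a\rangle,b)$ is an anchor of type $0$ for every tree outside
$Z_1$. So passing from $Z_1$ to $X$ costs at most $2M_0$ colors.

Lemma~\ref{countable} now gives
$$\asdim\Gamma\le d+3(\rho-1)+2\sum_{j=0}^{\rho-1}M_j
=d+(10\rho+3)(\rho-1)\le d+10\rho^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Set $\kappa=k+2N-1$, so that $\kappa\le2\rho-1$. If $\kappa=0$, the group is trivial.
We show by induction on $\kappa\ge1$ that
$$\asdim\Out(G,\Ft)\le 2D\kappa+10\rho^2(\kappa-1),$$
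which implies the theorem.

The sporadic cases are described in \cite{Lev2}; see also \cite[Section~5.1]{BGH}.
For $G=\bbZ$ the group is finite. For $G=G_1*G_2$ it is
$G_1/Z(G_1)\times G_2/Z(G_2)$. For $G=G_1*\bbZ$ it contains
$(G_1\times G_1)/Z(G_1)$ with index $2$, and this is an extension of $G_1/Z(G_1)$ by
$G_1$. In each case the dimension is at most $2D$.

Now let $(G,\calf)$ be nonsporadic, and let $A$ be a proper free factor. Let $\calf'$
consist of $A$ and of suitable conjugates of those $G_i$ that are not conjugate into
$A$. Since $A$ is malnormal, restriction defines a homomorphism
$$\mathrm{Stab}_\Gamma([A])\to\Out(A,\calf_{|A}^{(\mathrm t)}),$$
whose kernel lies in $\Out(G,\calf'^{(\mathrm t)})$. The complexities $\kappa_1$ of
$(A,\calf_{|A})$ and $\kappa_2$ of $(G,\calf')$ are positive and add up to $\kappa$.
Both pairs have Kurosh rank at most $\rho$. Both satisfy the hypothesis with the same
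$D$, because $\asdim A\le D$ and $A$ is either cyclic or centerless. By induction,
\eqref{hyp} holds with $d=2D\kappa+10\rho^2(\kappa-2)$. Theorem~\ref{inductive}
completes the induction.
\end{proof}

Taking $k=0$ and $D=1$ gives $\asdim\Out(F_N)\le20N^3$. Restricting automorphisms to
the factors gives the following consequence.

\begin{cor}\label{cor-free}
If all the groups $G_i$, $G_i/Z(G_i)$ and $\Out(G_i)$ have finite asymptotic
dimension, then so does the subgroup of $\Out(G)$ that preserves the conjugacy class
of each $G_i$.\qed
\end{cor}

For the Grushko decomposition of a finitely generated group, this subgroup has finite
index in $\Out(G)$.

\subsection{Automorphisms of hyperbolic and relatively hyperbolic groups}

\begin{lemma}\label{one-ended}
If $G$ is one-ended, and is hyperbolic or toral relatively hyperbolic, then $\Out(G)$
has finite asymptotic dimension.
\end{lemma}

\begin{proof}
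By JSJ theory (\cite{Lev2}, \cite[Section~4]{GL}), a subgroup of finite index of
$\Out(G)$ maps to a finite product of groups, with finitely generated virtually
abelian kernel. Each factor either lies in some $\mathrm{GL}_n(\bbZ)$, or maps with
finite kernel to $\Out(O)$, where $O$ is the fundamental group of a compact hyperbolic
$2$-orbifold. Factors of the first kind are covered by \cite{Ji}.

For the second kind, let $O'\subseteq O$ be a characteristic subgroup of finite index
that is free or a closed orientable surface group. As in \cite[Section~5.2]{BGH}, the
quotient of $\Aut(O)$ by the conjugations by $O'$ maps with finite kernel onto
$\Out(O)$, and with finite kernel into $\Out(O')$. The last group has finite
asymptotic dimension by Theorem~\ref{main} or by \cite{BBF}.
\end{proof}

If $G$ is torsion-free and toral relatively hyperbolic, then so are its Grushko
factors. They have finite asymptotic dimension \cite{Osi}, and each is abelian or
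centerless. So Lemma~\ref{one-ended} and Corollary~\ref{cor-free} prove the second
case of Theorem~\ref{main-0}.

Torsion requires a further argument, based on the trees of cylinders of Guirardel and
Levitt (compare \cite{GL}). We use some standard facts about hyperbolic groups. There
are finitely many conjugacy classes of finite subgroups. Centralizers of subgroups,
normalizers of finite subgroups, and vertex groups of splittings over finite groups
are hyperbolic. The center of a hyperbolic group is finitely generated, and the
quotient by it is hyperbolic.

\begin{theo}
If $G$ is any hyperbolic group, then $\Out(G)$ has finite asymptotic dimension.
\end{theo}

\begin{proof}
We work among hyperbolic groups whose finite subgroups have order at most some fixed
$m_0$. Let $m$ be the least order of a finite group over which $G$ splits, with
$m=m_0+1$ if there is none. We use downward induction on $m$. If $m=m_0+1$, then $G$
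is finite or one-ended, and Lemma~\ref{one-ended} applies.

Otherwise, accessibility provides a minimal $G$-tree $T$ whose edge stabilizers have
order $m$, and whose vertex stabilizers do not split over groups of order at most $m$.
Call a vertex $v$ \emph{large} if $|G_v|>m$. In that case $v$ is the only point fixed
by $G_v$, so $G_v$ is its own normalizer.

\smallskip\noindent\textbf{Step 1: vertex groups.}
The stabilizers of large vertices are the maximal subgroups of order greater than $m$
that are elliptic in every splitting over groups of order at most $m$. So automorphisms
permute them. A subgroup of finite index of $\Out(G)$ preserves their conjugacy classes
and acts by conjugation on every finite subgroup. It maps to a finite product of groups
$\Out(G_v)$, which have finite asymptotic dimension by induction. It remains to treat
the kernel $\Gamma_1$, whose elements act by conjugation on every vertex stabilizer.

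\smallskip\noindent\textbf{Step 2: normalizers of edge groups.}
Let $F$ be an edge stabilizer, and let $N_F$ be its normalizer. Every edge fixed by $F$
has stabilizer exactly $F$. So $N_F/F$ acts cocompactly on the fixed subtree of $F$,
with trivial edge stabilizers. This writes $N_F/F$ as a free product of a free group
and of hyperbolic groups $(G_v\cap N_F)/F$.

An element of $\Gamma_1$ has a representative that is the identity on $F$. On a vertex
stabilizer containing $F$, this representative is the conjugation by an element that
centralizes $F$, and hence lies in $N_F$. So $\Gamma_1$ maps to the group
$\Out(N_F/F,\Ft)$ of this free product, which has finite asymptotic dimension by
Theorem~\ref{main}. Only finitely many automorphisms of the finitely generated group
$N_F$ induce the identity on $N_F/F$. Let $F$ range over representatives of the
conjugacy classes of edge stabilizers, and pass to a subgroup of finite index in the
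common kernel. We are reduced to a group $\Gamma_2$ whose elements act by conjugation
on every $G_v$ and every $N_F$.

\smallskip\noindent\textbf{Step 3: twists.}
Let $\Delta$ be the bipartite graph whose vertices are the large vertices $v$ and the
edge stabilizers $F$, with $v$ joined to $F$ if $F$ stabilizes an edge at $v$. It is
connected, since two adjacent edges of $T$ either meet at a large vertex or have the
same stabilizer. The group $G$ acts on $\Delta$ with finitely many orbits of edges.
The stabilizer $G_u$ of a vertex $u$ of $\Delta$ is $G_v$ or $N_F$. For an edge
$e=(v,F)$, let $C_e$ be the centralizer in $G$ of $G_e=G_v\cap N_F$. Since
$F\subseteq G_e$, we have $C_e\subseteq N_F$. Let $\Pi$ be the product of the $C_e$
over representatives of the orbits of edges.

Consider the pairs $(\phi,(g_u)_u)$ in which $\phi$ represents an element of
$\Gamma_2$, agrees on each $G_u$ with the conjugation by $g_u$, and satisfies
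$g_{au}=\phi(a)g_ua^{-1}$ for all $a\in G$. They form a group $E$, with product
$(\phi\phi',(\phi(g'_u)g_u)_u)$, and $E$ maps onto $\Gamma_2$. For $e=(v,F)$, set
$z_e=g_F^{-1}g_v\in C_e$. Then $z_{ae}=az_ea^{-1}$. Since $z'_e\in N_F$, the element
associated with a product is
$$g_F^{-1}\phi(z'_e)g_v=z'_ez_e .$$
So the $z_e^{-1}$ define a homomorphism $E\to\Pi$. On its kernel, all the $g_u$ equal a
single $g$ because $\Delta$ is connected, and then $\phi$ is the conjugation by $g$.

Hence $\Gamma_2=\bar E/Z_0$, where $\bar E\subseteq\Pi$ is the image of $E$, and $Z_0$
is the image of the pairs with $\phi=\mathrm{id}$. For such a pair, $g_v$ centralizes
$G_v$, so it lies in $Z(G_v)\subseteq G_e$. Also $g_F$ centralizes $N_F$, which
contains $C_e$. Thus $Z_0$ is central in $\Pi$. So $\Gamma_2$ maps to $\Pi/Z(\Pi)$, a
finite product of hyperbolic groups, with finitely generated abelian kernel. It
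therefore has finite asymptotic dimension.
\end{proof}

\subsection{Automorphisms of right-angled Artin groups}

For the last case of Theorem~\ref{main-0} we follow \cite[Section~5.3]{BGH}, by
induction on the number of vertices in the defining graph of $G$. If the graph is
complete, then $\Out(G)=\mathrm{GL}_n(\bbZ)$, and \cite{Ji} applies.

If it is connected but not complete, we use the results of Charney and Vogtmann
\cite[Corollary~3.3, Theorem~4.2 and Proposition~4.4]{ChV}. A subgroup of finite index
of $\Out(G)$ maps, with finitely generated abelian kernel, to a finite product of outer
automorphism groups of right-angled Artin groups on proper subgraphs. The induction
hypothesis applies to these.

If the graph is disconnected, the Grushko factors $G_i$ are given by its components
with at least two vertices. Both $G_i$ and $G_i/Z(G_i)$ are right-angled Artin groups,
so they have finite asymptotic dimension \cite{Wri}. Corollary~\ref{cor-free} and the
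induction hypothesis complete the proof of Theorem~\ref{main-0}.\qed

\section{Complements}\label{sec-compl}

The hypothesis of Theorem~\ref{main} cannot be weakened.

\begin{prop}\label{necessary}
If $(G,\calf)$ is nonsporadic, then $\Out(G,\Ft)$ has finite asymptotic dimension if
and only if all the groups $G_i$ and $G_i/Z(G_i)$ do.
\end{prop}

\begin{proof}
One direction is Theorem~\ref{main}. For the other, write $G=G_i*B*C$ with $B$ and $C$
nontrivial and every other $G_j$ contained in one of them. Conjugating $B$ by elements
of $G_i$, while fixing $G_i*C$, embeds $G_i$ in $\Out(G,\Ft)$. Conjugating $G_i$ by its
own elements, while fixing $B*C$, embeds $G_i/Z(G_i)$.
\end{proof}

We see no reason for the cubic bound to be sharp. The induction has about $2N$ steps,
and each costs a quadratic number of colors. In the other direction, $\Out(F_N)$
contains $\bbZ^{2N-3}$, and $2N-3$ is its virtual cohomological dimension \cite{CuV}.
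Thus
$$2N-3\le\asdim\Out(F_N)\le20N^3 .$$

\begin{question}
Is $\asdim\Out(F_N)$ equal to $2N-3$? Is it at least bounded by a linear function of
$N$?
\end{question}

\end{document}
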